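\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}

\newcommand\RR{\mathbb R}\newcommand\PP{\mathbb P}\newcommand\CC{\mathbb C}
\newcommand\NN{\mathbb N}\newcommand\ZZ{\mathbb Z}\newcommand\QQ{\mathbb Q}
\newcommand\Oc{\mathcal O}\newcommand\Ac{\mathcal A}\newcommand\Cc{\mathcal C}
\newcommand\Rc{\mathcal R}\newcommand\Dc{\mathcal D}
\newcommand\ii{\mathbf i}\newcommand\jj{\mathbf j}\newcommand\hh{\mathsf h}
\newcommand\cyl[1]{\langle #1\rangle}
\DeclareMathOperator\Pic{Pic}\DeclareMathOperator\Cox{Cox}
\DeclareMathOperator\Proj{Proj}\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\SL{SL}\DeclareMathOperator\tr{tr}
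\DeclareMathOperator\code{code}\DeclareMathOperator\out{out}

\title{Finite generation of Cox rings is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that no algorithm decides whether a $\QQ$-factorial projective variety is a Mori dream space, even among rational varieties of Picard number two. The proof has two parts. First, we show that the finite generation of a ring of sections, graded by a lattice of line bundles containing an ample one, is equivalent to the finite generation of the whole Cox ring of such a variety. Second, we encode the halting problem in rings of sections on one fixed smooth variety, by means of a Coxeter group acting birationally on it.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a normal, $\QQ$-factorial, complex projective variety such that $\Pic(X)$ is a lattice. Its Cox ring is the graded algebra
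$$
\Cox(X)=\bigoplus_{L\in\Pic(X)}H^0(X,L).
$$
Hu and Keel \cite{HK} proved that this algebra is finitely generated exactly when $X$ is a \textit{Mori dream space}, and that the minimal model program can then be run for every divisor on $X$. Log Fano varieties have this property \cite{BCHM}. Outside this class, single examples can be very hard. For instance, the case of $\overline M_{0,7}$ was treated only recently \cite{Braun}.

\bigskip

There are algorithms that compute Cox rings, and related rings of invariants, when these are finitely generated \cite{DK,HKL,HLU}. They do not terminate in the opposite case. Another approach is to give the Cox ring a combinatorial description. Francone \cite{Francone} constructs graded upper cluster algebras inside Cox rings, and inside rings of sections of sheaves of divisorial algebras. He singles out finite generation as a problem that this method does not yet reach, for lack of a general criterion. Enwright, Francone, Moraga and Spink \cite{EFMS} later obtained sufficient conditions in the cluster setting through Fano geometry.

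\bigskip

Our main result is that, for Cox rings, there is no effective general criterion.

\begin{theo}\label{thm:main}
There is an algorithm which, given a Turing machine, produces equations with rational coefficients for a normal, $\QQ$-factorial, rational projective variety $X$ with $\Pic(X)\simeq\ZZ^2$, such that
$$
\Cox(X)\text{ is finitely generated}\iff\text{the machine halts}.
$$
In particular, no algorithm decides whether such a variety is a Mori dream space.
\end{theo}

The Picard number is optimal: if $\Pic(X)\simeq\ZZ$, then $\Cox(X)$ is the section ring of an ample line bundle. Applying Theorem \ref{thm:main} to a machine that searches for a contradiction in ZFC, and using G\"odel's second incompleteness theorem, we get the following.

\begin{coro}
If ZFC is consistent, one can write down a variety $X$ as in Theorem \ref{thm:main} which is not a Mori dream space, and for which this cannot be proved in ZFC.
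\end{coro}

Theorem \ref{thm:main} is the combination of two results. As in \cite{Francone}, to a collection $L=(L_1,\dots,L_r)$ of line bundles on a variety $Z$ we attach the ring
$$
\Rc_L(Z):=\bigoplus_{a\in\ZZ^r}H^0(Z,a_1L_1+\dots+a_rL_r).
$$

\textbf{1. Cox rings in Picard number two are universal.}

\begin{theo}\label{thm:universal}
Let $Z$ be a smooth projective variety, and let $L$ be a finite collection of line bundles generating a subgroup of $\Pic(Z)$ that contains an ample class. There is a normal, $\QQ$-factorial, rational projective variety $X$ with $\Pic(X)\simeq\ZZ^2$ such that $\Cox(X)$ is finitely generated if and only if $\Rc_L(Z)$ is. If $Z$ and $L$ are defined over $\QQ$, so is $X$, and it can be computed from them.
\end{theo}

The difficulty is that a Cox ring involves all line bundles. If $\Cox(Z)$ is not finitely generated, no projective variety mapping onto $Z$ is a Mori dream space \cite{Okawa}, however well behaved $\Rc_L(Z)$ may be. In our construction only a Galois cover of $X$ maps onto $Z$. The Galois group removes the unwanted classes from $\Pic(X)$. The wanted class and its conjugates are then reintroduced through a toric fibration, in such a way that two different conjugates never occur together.

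\bigskip

\textbf{2. Rings of sections on a fixed variety.}

\begin{theo}\label{thm:fixed}
There exist a smooth rational projective variety $Z$ over $\QQ$, an integer $r$, and an algorithm with the following property. Given a Turing machine, the algorithm produces line bundles $L=(L_1,\dots,L_r)$ on $Z$, defined over $\QQ$ and generating a subgroup that contains an ample class, such that $\Rc_L(Z)$ is finitely generated if and only if the machine halts.
\end{theo}

A Coxeter group acts birationally on $Z$, and a slice of the effective cone of $Z$ is the imaginary cone of this group \cite{Kac,Dyer}. We cut this cone with a rational hyperplane, and finite generation depends on whether the hyperplane contains a limit root \cite{DHR}.

The birational involutions we use are variants of those studied on varieties of Wehler type in \cite{CO,Yanez,OYZ}. The idea of encoding a computation in the intersection of a fractal with a linear space goes back to Dube \cite{Dube}, who treated self-affine sets. For related undecidability results on groups of matrices, see \cite{BK,Carvalho}. Here we have to carry out such an encoding with integral reflections, since these are the transformations that we can realize geometrically.

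\bigskip

\textbf{Conclusion and further developments.}
The varieties of Theorem \ref{thm:main} are singular, and the construction gives no bound on their dimension. Their smooth loci have the same rings of sections, so the problem is also undecidable for smooth quasi-projective varieties. We do not prove undecidability for Cox rings of smooth projective varieties, nor for upper cluster algebras. The latter need not be finitely generated \cite{Speyer}, and it would be interesting to know whether they form a decidable class.

\subsection{Structure of the paper}

Section \ref{sec:prelim} collects standard facts on rings of sections and on tag systems. Theorem \ref{thm:universal} is proved in Section \ref{sec:universal}. Section \ref{sec:cone} attaches a variety to a Coxeter group and gives two tests for finite generation. Section \ref{sec:tag} constructs the Coxeter group we need and proves Theorems \ref{thm:fixed} and \ref{thm:main}.

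\section{Preliminaries}\label{sec:prelim}

\textbf{General notation.} Varieties are irreducible and defined over $\CC$. Line bundles are written additively, and $0\in\NN$. By a \textit{monoid} we mean a finitely generated submonoid of a lattice.

\subsection{Rings of sections}

Let $V$ be a normal projective variety, $S$ a monoid and $D:S\to\Pic(V)$ a homomorphism. Lifting $D$ to a homomorphism with values in Cartier divisors, we obtain a domain
$$
R(V,D):=\bigoplus_{s\in S}H^0(V,D(s))\subseteq\CC(V)[S].
$$
Up to graded isomorphism, it does not depend on the lift. The next lemma is well known, see \cite{ADHL,HK,Okawa}.

\begin{lemma}\label{lem:fg}
\begin{enumerate}
\item Let $\psi:S'\to S$ be a homomorphism of monoids. If $R(V,D)$ is finitely generated, so is $R(V,D\circ\psi)$. The converse holds if every element of $S$ has a positive multiple in $\psi(S')$.
\item Let $p:V'\to V$ be a finite surjective morphism of normal projective varieties. Then $R(V,D)$ is finitely generated if and only if $R(V',p^*D)$ is.
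\item If every $D(s)$ is globally generated, then $R(V,D)$ is finitely generated.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R\subseteq R'$ be an integral extension of subalgebras of a finitely generated field extension of $\CC$. By the finiteness of integral closure and the Artin--Tate lemma, $R$ is finitely generated if and only if $R'$ is.

The ring $R(V,D\circ\psi)$ is the ring of invariants of a torus acting on $R(V,D)\otimes\CC[S']$. Under the additional hypothesis, $R(V,D)$ is integral over the image of $R(V,D\circ\psi)$. This proves 1. In 2, each homogeneous element of $R(V',p^*D)$ is a root of its characteristic polynomial, whose coefficients lie in $R(V,D)$. Statement 3 is a theorem of Zariski for $S=\NN^k$ \cite[Lemma 2.8]{HK}, and the general case follows from 1.
\end{proof}

\subsection{Tag systems}

A \textit{tag system} consists of a finite alphabet $\Sigma$, a \textit{halting letter} $\hh\in\Sigma$, and a non-empty word $\theta(b)$ in $\Sigma$ for each letter $b\neq\hh$. One step of computation transforms a word $bb'v$, where $b\ne\hh$ and $b'$ are letters, into $v\,\theta(b)$. A word $w$ is \textit{admissible} if every word of the computation starting from $w$ begins with $\hh$ or has length at least two. It \textit{halts} if one of these words begins with $\hh$.

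We use the theorem of Cocke and Minsky \cite{CM}, applied to a universal machine, in the form recalled in \cite{Rogozhin}.

\begin{theo}\label{thm:tag}
There exist a tag system and an algorithm that assigns to each Turing machine an admissible word, which halts if and only if the machine halts.
\end{theo}

For an admissible word $w$, define letters $\omega_0,\omega_1,\dots$ recursively by
$$
\omega_0\omega_1\omega_2\cdots=w\,\theta(\omega_0)\,\theta(\omega_2)\,\theta(\omega_4)\cdots,
$$
stopping at the first $n$ with $\omega_{2n}=\hh$. After $n$ steps, the current word is $w\,\theta(\omega_0)\cdots\theta(\omega_{2n-2})$ with its first $2n$ letters removed. It is non-empty and begins with $\omega_{2n}$. Thus $w$ halts if and only if $\omega_{2n}=\hh$ for some $n$.

\section{From rings of sections to Cox rings}\label{sec:universal}

\textbf{Assumptions.} In this section $Z$ and $L$ are as in Theorem \ref{thm:universal}. We regard $L$ as a homomorphism $\ZZ^r\to\Pic(Z)$.

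\subsection{Reduction to two line bundles}

For line bundles $A$ and $M$ on a projective variety $V$, set
$$
R(V;A,M):=\bigoplus_{d\in\ZZ,\ k\in\NN}H^0(V,dA+kM).
$$
We start with the usual projective bundle argument.

\begin{lemma}\label{lem:two}
There are a smooth projective variety $V$ of dimension $n\geq2$ and very ample line bundles $A$ and $M$ on it, with $N:=A^n\geq3$, such that $R(V;A,M)$ is finitely generated if and only if $\Rc_L(Z)$ is.
\end{lemma}

\begin{proof}
Ampleness is an open condition, so there are vectors $a_1,\dots,a_m\in\ZZ^r$ spanning $\QQ^r$, with $m\geq3$, such that each $L(a_s)$ is very ample. Let $V$ be the bundle of rank one quotients of $\bigoplus_sL(a_s)$. Let $A:=\Oc_V(1)$, which is very ample, and let $M$ be the pullback of $-L(a_1+\dots+a_m)$. Then
$$
R(V;A,M)=\bigoplus_{(e,k)\in\NN^m\times\NN}H^0\Bigl(Z,L\bigl(\textstyle\sum_s(e_s-k)a_s\bigr)\Bigr).
$$
The vectors $\sum_s(e_s-k)a_s$ form a subgroup of finite index in $\ZZ^r$, so Lemma \ref{lem:fg}.1 gives the equivalence. By the same lemma, we may replace $A$ by $2A$, and then add a large multiple of $A$ to $M$.
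\end{proof}

Let $\pi:V\to\PP^n$ be given by $n+1$ general sections of $A$. It is finite of degree $N$. Its monodromy group $G$ is the full symmetric group $\mathfrak S_N$, by the uniform position theorem \cite[Chapter III, \S1]{ACGH} applied to the preimage of a general line.

Let $\widetilde\pi:\widetilde V\to\PP^n$ be the normalization of $\PP^n$ in the Galois closure of $\CC(V)$. There are $N$ morphisms $p_1,\dots,p_N:\widetilde V\to V$ over $\PP^n$, and $G$ permutes them. The line bundle $\widetilde A:=\widetilde\pi^*\Oc(1)$ equals $p_i^*A$ for every $i$. Choose a general divisor $C\in|M|$ and set $C_i:=p_i^*C$.

\begin{lemma}\label{lem:Ci}
The Cartier divisors $C_1,\dots,C_N$ are prime and pairwise distinct. Moreover, $C_1+\dots+C_N\sim\nu\widetilde A$ for some integer $\nu$.
\end{lemma}

\begin{proof}
The morphism $p_i$ is finite and $n\geq2$, so $C_i$ is prime by Bertini's theorem. For $i\ne j$, the equality $p_i^*C=p_j^*C$ is a closed condition on $C$. It fails for some $C$, because $|M|$ separates points. Finally, the norm of a function $c$ on $V$ is $\prod_ip_i^*c$. Hence $\sum_iC_i=\widetilde\pi^*\pi_*C$.
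\end{proof}

\subsection{A toric fibration and its quotient}

For $u\in\NN^N$, consider the Cartier divisor
$$
\Dc(u):=\sum_{i=1}^N\Bigl(\min_{j\neq i}u_j\Bigr)C_i.
$$
Since $\Dc(u)+\Dc(u')\leq\Dc(u+u')$, we obtain a sheaf of algebras on $\widetilde V$,
$$
\Ac:=\bigoplus_{u\in\NN^N}\Oc_{\widetilde V}\bigl(\Dc(u)\bigr)z^u\subseteq\CC(\widetilde V)[z_1,\dots,z_N],
$$
which we grade by the total degree in $z$. This is a sheaf of the kind attached to polyhedral divisors by Altmann and Hausen \cite{AH}.

For $i\neq j$, let
$$
S_{ij}:=\{u\in\NN^N:\ u_i\leq u_j\leq u_l\text{ for all }l\neq i\}.
$$
These monoids cover $\NN^N$. The reason for our choice of $\Dc$ is the formula
\begin{equation}\label{eq:key}
\Dc(u)=u_i\sum_lC_l+(u_j-u_i)C_i\ \sim\ p_i^*\bigl(\nu u_iA+(u_j-u_i)M\bigr)\qquad(u\in S_{ij}),
\end{equation}
whose right hand side involves only one of the maps $p_1,\dots,p_N$.

As $\Dc$ is additive on each $S_{ij}$, the algebra $\Ac$ is of finite type. It is normal, because it is cut out in $\CC(\widetilde V)[z]$ by valuations. These are the monomial valuations $fz^u\mapsto\operatorname{ord}_{C_i}(f)+u_j$ for $j\neq i$, and $fz^u\mapsto\operatorname{ord}_\Gamma(f)$ for the other prime divisors $\Gamma$ of $\widetilde V$. The group $G$ acts on $\Ac$, permuting the $z_i$ as it permutes the $C_i$.

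\begin{definition}
We set $\widetilde X:=\Proj_{\widetilde V}\Ac$ and $X:=\widetilde X/G=\Proj_{\PP^n}(\widetilde\pi_*\Ac)^G$. We denote by $q:\widetilde X\to\widetilde V$ and $f:X\to\PP^n$ the projections.
\end{definition}

Both varieties are normal and projective. For a sufficiently divisible $m>0$, the sheaf $\xi:=\Oc_X(m)$ is an $f$-ample line bundle, and its pullback to $\widetilde X$ is $\Oc_{\widetilde X}(m)$. We fix such an $m$ and set $H:=f^*\Oc(1)$.

\begin{prop}\label{prop:pic}
The variety $X$ is rational and $\QQ$-factorial. We have $\Pic(X)\simeq\ZZ^2$, and $H$ and $\xi$ generate a subgroup of finite index.
\end{prop}

\begin{proof}
By Galois descent for vector spaces, $\CC(\widetilde V)[z]^G$ is a polynomial ring over $\CC(\PP^n)$ in $N$ linear forms. So the generic fibre of $f$ is $\PP^{N-1}$ over $\CC(\PP^n)$, and $X$ is rational.

We determine the vertical prime divisors. Since $\Ac$ is locally free, $q$ is flat. Hence the vertical prime divisors of $\widetilde X$ correspond to the components of the fibres of $q$ over the generic points of the prime divisors $\Gamma$ of $\widetilde V$. If $\Gamma$ is none of the $C_i$, this fibre is a projective space. If $\Gamma=C_i$, let $\Oc$ be its local ring and $c$ a uniformizer. The stalk of $\Ac$ is
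$$
\Oc[z_1,\dots,z_N,y]\Big/\Bigl(cy-\prod_{j\neq i}z_j\Bigr).
$$
The fibre thus has the $N-1$ components $\{z_j=0\}$, with $j\ne i$. The stabilizer of $i$ in $G$ permutes them transitively.

The group $G$ is also transitive on the prime divisors of $\widetilde V$ over a given prime divisor $P$ of $\PP^n$. It follows that $X$ has exactly one prime divisor over $P$, which is therefore a rational multiple of $f^*P$.

The class group of the generic fibre of $f$ is $\ZZ$, and $\xi$ has non-zero degree on it. Hence every Weil divisor on $X$ is $\QQ$-linearly equivalent to a rational combination of $H$ and $\xi$. These two classes are independent, so $X$ is $\QQ$-factorial and $\Pic(X)$ has rank two. Finally, $\Pic(X)$ embeds in the Picard group of a resolution of $X$, which is a lattice because $X$ is rational.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:universal}]
The algebra $\Ac$ is normal and its irrelevant ideal has height $N\geq2$. Therefore $q_*\Oc_{\widetilde X}(km)=\Ac_{km}$ for every $k\in\ZZ$. By Proposition \ref{prop:pic} and Lemma \ref{lem:fg}, finite generation is equivalent for the following four rings:
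$$
\Cox(X),\qquad\bigoplus_{d,k\in\ZZ}H^0(X,dH+k\xi),\qquad\bigoplus_{d\in\ZZ,\ k\in\NN}H^0\bigl(\widetilde V,\Ac_{km}(d\widetilde A)\bigr),
$$
$$
\mathcal S:=\bigoplus_{(d,u)\in\ZZ\times\NN^N}H^0\bigl(\widetilde V,d\widetilde A+\Dc(u)\bigr)z^u.
$$
For the last equivalence, note that the third ring is a Veronese subring of the domain $\mathcal S$, over which $\mathcal S$ is integral.

Let $\mathcal S_{ij}$ be the part of $\mathcal S$ with degrees in $\ZZ\times S_{ij}$. These finitely many subalgebras span $\mathcal S$, and $\mathcal S_{ij}$ is a ring of torus invariants of $\mathcal S\otimes\CC[\ZZ\times S_{ij}]$. So $\mathcal S$ is finitely generated if and only if every $\mathcal S_{ij}$ is. The homomorphism
$$
\ZZ\times S_{ij}\longrightarrow\ZZ\times\NN,\qquad(d,u)\longmapsto(d+\nu u_i,\ u_j-u_i)
$$
is surjective. By \eqref{eq:key} and Lemma \ref{lem:fg}, the ring $\mathcal S_{ij}$ is finitely generated if and only if $R(V;A,M)$ is. Lemma \ref{lem:two} now gives the first assertion.

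Assume that $Z$ and $L$ are given over $\QQ$. Very ampleness can be tested with Gr\"obner bases, so $(V,A,M)$ can be computed. We need that $\pi$ is finite with geometric monodromy $\mathfrak S_N$, and that the $C_i$ are geometrically prime and distinct. These conditions hold for general choices, hence for some rational choices. They can be tested by elimination, normalization and absolute primary decomposition, so we find $\pi$ and $C$ by enumeration.

As the geometric monodromy group is the full symmetric group, $\widetilde V$, the $p_i$ and the action of $G$ are defined over $\QQ$. Generators of the monoids $S_{ij}$ give local generators of $\Ac$. Computing invariants of the finite group $G$ gives affine charts of $X$. A search for a very ample combination of $H$ and $\xi$ then gives projective equations.
\end{proof}

\section{Imaginary cones as cones of effective divisors}\label{sec:cone}

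\textbf{Assumptions.} In this section $I$ is a finite set with at least two elements. The space $\RR^I$ carries a symmetric bilinear form such that
\begin{equation}\label{eq:form}
(e_i,e_i)=1,\qquad(e_i,e_j)=-m_{ij}\quad\text{with }m_{ij}\in\ZZ,\ m_{ij}\geq2\qquad(i\neq j).
\end{equation}

\subsection{The Coxeter group}

\textbf{General notation.} For $c\in\RR^I$, we write $|c|$ for the sum of its coordinates, and $c\geq0$ if all of them are non-negative. We set
$$
\lambda_i(c):=-2(c,e_i),\qquad s_i(c):=c+\lambda_i(c)e_i.
$$
The reflections $s_i$ generate a group $W$ of isometries of $\ZZ^I$. A \textit{path} is a non-empty word $\ii=i_1\cdots i_n$ in $I$ in which consecutive letters are different. We attach to it
$$
s_\ii:=s_{i_1}\cdots s_{i_n},\qquad\beta(\ii):=s_{i_1}\cdots s_{i_{n-1}}(e_{i_n}).
$$
By telescoping, we have
\begin{equation}\label{eq:telescope}
s_\ii(c)=c+\sum_{t=1}^n\lambda_{i_t}(c)\,\beta(i_1\cdots i_t).
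\end{equation}
Finally, we consider the closed convex cones
$$
K:=\{c\geq0:\ \lambda_i(c)\geq0\text{ for all }i\},\qquad\Cc:=\{c:\ w(c)\geq0\text{ for all }w\in W\}.
$$
The vector $\sum_ie_i$ is interior to $K$, and $e_i+e_j\in K$ for $i\neq j$. The union of the cones $w(K)$ is the \textit{imaginary cone}. We prove the few standard facts about it that we need.

\begin{lemma}\label{lem:coxeter}
\begin{enumerate}
\item If $c\geq0$ and $i\neq j$, then $\lambda_i(c)+\lambda_j(c)\geq2|c|$.
\item If $\ii$ is a path of length $n$, then $\beta(\ii)\geq0$ and $|\beta(\ii)|\geq3^{n-1}$.
\item We have $K\subseteq\Cc$, and every integral point of $\Cc$ lies in some $w(K)$.
\item If $c$ and $c'$ are non-zero integral points of $\Cc$, then $(c,c')\leq0$ and $(c,c)<0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\lambda_i(c)=2\sum_{l\neq i}m_{il}c_l-2c_i$, which gives 1. If $c\geq0$ has a largest coordinate $c_j$ and $i\neq j$, then the $i$-th coordinate of $s_i(c)$ is at least $4c_j-c_i\geq3c_j$. Statement 2 follows by induction.

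The inclusion $K\subseteq\Cc$ follows from 2 and \eqref{eq:telescope}. In the orbit of an integral point of $\Cc$, choose $c$ with $|c|$ minimal. Since $|s_i(c)|=|c|+\lambda_i(c)$, we have $c\in K$. This proves 3.

In 4 we may assume that $c\in K$. Then $-2(c,c')=\sum_i\lambda_i(c)c_i'\geq0$. The vector $c$ has at least two positive coordinates, because $\lambda_i(e_i)<0$. By 1, at most one $\lambda_i(c)$ vanishes. Hence $(c,c)<0$.
\end{proof}

\subsection{The variety}

Consider the graph with vertex set $I$ and with $m_{ij}$ edges between $i$ and $j$. Let $v_i$ be the valence of $i$ and let $F_i:=\CC^{v_i+2}$. In this subsection, projective spaces parametrize lines.

\begin{definition}\label{def:Z}
Let $Z$ be the variety of collections
$$
x_i\in\PP(F_i),\qquad q_i\in\PP(\Sym^2F_i^*),\qquad b_e\in\PP(F_i^*\otimes F_j^*),
$$
indexed by the vertices $i$ and the edges $e=ij$, such that $q_i(x_i)=0$ and $b_e(x_i,x_j)=0$.
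\end{definition}

The variety $Z$ is a fibre product of projective bundles over $\prod_i\PP(F_i)$. So it is smooth, projective, rational and defined over $\QQ$. Let $H_i$, $Q_i$ and $B_e$ be the hyperplane classes of the factors containing $x_i$, $q_i$ and $b_e$. We define a homomorphism $L:\ZZ^I\to\Pic(Z)$ by
$$
L(c):=\sum_i\lambda_i(c)H_i+\sum_ic_iQ_i+\sum_{e=ij}2(c_i+c_j)B_e.
$$
The line bundle $L(c)$ is globally generated if $c\in K$, and ample if $c$ is interior to $K$. For a monoid $S\subseteq\ZZ^I$, we write $R_S:=R(Z,L_{|S})$.

\begin{prop}\label{prop:Z}
\begin{enumerate}
\item For each $i$, there is an involution $\sigma_i$ of an open subset $Z_i\subseteq Z$, whose complement has codimension at least two, such that $\sigma_i^*L(c)=L(s_i(c))$ for all $c$. In particular, $R_S\simeq R_{w(S)}$ for every $w\in W$.
\item We have $H^0(Z,L(c))\neq0$ if and only if $c\in\Cc$.
\end{enumerate}
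\end{prop}

\begin{proof}
At a point of $Z$, the $v_i$ linear forms $b_e(-,x_j)$ on $F_i$, where $e=ij$, vanish at $x_i$. When they are independent, their common kernel is a plane $\Pi$ containing $x_i$. Let $Z_i$ be the locus where they are independent and $q_i$ is not identically zero on $\Pi$.

Fix all the points $x_j$. The forms above are then arbitrary elements of $x_i^\perp$, which has dimension $v_i+1$. So they are dependent in codimension two. Given $\Pi$, the vanishing of $q_i$ on $\Pi$ imposes two further linear conditions on $q_i$. Hence $Z\setminus Z_i$ has codimension at least two.

On $Z_i$, the planes $\Pi$ form a vector bundle, and
$$
\det\Pi^*=N_i:=\sum_{e=ij}(H_j+B_e).
$$
The line spanned by $q_i$ in $\Sym^2\Pi^*$ is the product of the annihilator of $x_i$ and the annihilator of a second line subbundle $x_i'$ of $\Pi$. Let $\sigma_i$ replace $x_i$ by $x_i'$. Since $\Pi$ and $q_i$ do not change, this is a regular involution of $Z_i$.

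The two annihilators have classes $N_i-H_i$ and $N_i-\sigma_i^*H_i$, and their product has class $-Q_i$. Therefore
$$
\sigma_i^*H_i=-H_i+2N_i+Q_i=H_i+L(e_i).
$$
The other hyperplane classes are fixed by $\sigma_i$. So $\sigma_i^*L(c)=L(c)+\lambda_i(c)L(e_i)=L(s_i(c))$. Sections on $Z_i$ extend to $Z$, and 1 follows.

Let $q_i$ vary in a pencil while all other coordinates stay fixed. The resulting lines cover $Z$, and $L(c)$ has degree $c_i$ on them. So if $L(c)$ has a non-zero section, then $c\geq0$, and 1 gives $c\in\Cc$. The converse follows from 1 and Lemma \ref{lem:coxeter}.3.
\end{proof}

\subsection{Hyperplane sections}

\begin{prop}\label{prop:test}
Let $\ell:\ZZ^I\to\ZZ$ be a linear form taking both signs on $K$, and let $\Lambda:=\ker\ell$. Then $L(\Lambda)$ contains an ample class, and the following hold.
\begin{enumerate}
\item Assume that there is an integer $n_0$ such that $\ell(\beta(\ii))\,\ell(\beta(\ii j))>0$ whenever $\ii j$ is a path and $\ii$ has length at least $n_0$. Then $R_\Lambda$ is finitely generated.
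\item Assume that there are paths $\ii_n$, of length tending to infinity, such that $\ell(\beta(\ii_n))/|\beta(\ii_n)|$ tends to zero. Then $R_\Lambda$ is not finitely generated.
\end{enumerate}
\end{prop}

\begin{proof}
The rational hyperplane $\Lambda_\RR$ meets the interior of $K$, which gives the ample class.

1. Let $c\in K\setminus\{0\}$ and let $\ii$ be a path of length $n\geq n_0$. Apply $\ell$ to \eqref{eq:telescope}. The contribution of $\ell(c)$ and of the terms with $t<n_0$ is at most $\gamma|c|$ in absolute value, where $\gamma$ depends neither on $c$ nor on $\ii$. For $t\geq n_0$, the numbers $\ell(\beta(i_1\cdots i_t))$ are non-zero integers of the same sign. Grouping these terms in consecutive pairs and using Lemma \ref{lem:coxeter}.1, we get
$$
|\ell(s_\ii(c))|\geq(n-n_0-\gamma)|c|.
$$
Hence $\Lambda\cap w(K)\neq\{0\}$ for only finitely many $w\in W$. By Proposition \ref{prop:Z} and Lemma \ref{lem:coxeter}.3, the ring $R_\Lambda$ is spanned by finitely many subalgebras $R_{\Lambda\cap w(K)}\simeq R_{w^{-1}(\Lambda)\cap K}$. Each of them is finitely generated by Lemma \ref{lem:fg}.3.

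2. Let $c_\infty$ be an accumulation point of the vectors $\beta(\ii_n)/|\beta(\ii_n)|$. It is non-zero and lies in $\Lambda_\RR$. Since $(\beta(\ii_n),\beta(\ii_n))=1$ and $|\beta(\ii_n)|\to\infty$, we have $(c_\infty,c_\infty)=0$. For fixed $w\in W$ and large $n$, the vector $w(\beta(\ii_n))$ is of the form $\beta(\jj)$, hence non-negative. So $c_\infty\in\Cc$.

Suppose that $R_\Lambda$ is finitely generated. By Proposition \ref{prop:Z}, the semigroup $\Lambda\cap\Cc$ is then generated by finitely many non-zero vectors $c^1,\dots,c^k$. The convex cone $\Lambda_\RR\cap\Cc$ has non-empty interior in $\Lambda_\RR$, so its rational points are dense in it. It is therefore the cone spanned by $c^1,\dots,c^k$. Lemma \ref{lem:coxeter}.4 now gives $(c_\infty,c_\infty)<0$, a contradiction.
\end{proof}

\section{A Coxeter group that simulates a tag system}\label{sec:tag}

\textbf{Assumptions.} In this section $(\Sigma,\hh,\theta)$ is the tag system of Theorem \ref{thm:tag}.

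\bigskip

We construct matrices $E_i\in\SL_2(\ZZ)$ which play the role of simple roots for the determinant form on $2\times2$ matrices. A path has two readings, $E_{i_1}^{-1}E_{i_2}E_{i_3}^{-1}\cdots$ and $E_{i_1}E_{i_2}^{-1}E_{i_3}\cdots$. The first will record what the tag system reads, and the second what it writes.

\bigskip

\textbf{General notation.} The group $\SL_2(\RR)$ acts on the circle $\RR\cup\{\infty\}$ by M\"obius transformations. An \textit{arc} is a proper closed connected subset $J$ with non-empty interior $J^\circ$. We denote by $J^c$ the complement of $J^\circ$. For $M=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, we set $\mu(M,s):=cs+d$. Then $\mu(MM',s)=\mu(M,M's)\,\mu(M',s)$ whenever $s$ and $M's$ are finite. If $c\neq0$, we have
\begin{equation}\label{eq:mobius}
\mu(M,s)=c\,\bigl(s-M^{-1}(\infty)\bigr),\qquad\tr M=c\,\bigl(M(\infty)-M^{-1}(\infty)\bigr).
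\end{equation}

\begin{lemma}\label{lem:trace}
Let $J$ be an arc. If $MJ\subseteq J^\circ$, then $|\tr M|>2$. The sign of the trace is multiplicative on such matrices. If $J\subseteq\RR$, it is the sign of $\mu(M,s)$ for $s\in J$.
\end{lemma}

\begin{proof}
The lines of $J$ fill two opposite convex cones of $\RR^2$. In a basis spanning one of them, the four entries of $M$ are non-zero and have the same sign. This sign is positive exactly when $M$ preserves each cone. The product of the diagonal entries exceeds $1$, because $\det M=1$. All the assertions follow.
\end{proof}

\subsection{Words and intervals}

Consider the alphabet
$$
\mathcal B:=\{o_0,o_1,o_2\}\sqcup\{t_0,t_1,t_2,\iota\}\sqcup\Sigma\sqcup\{\delta\}.
$$
The letters $o_0,o_1,o_2$ and their inverses are called \textit{blank}. Number the letters $x\in\mathcal B$ by consecutive integers $n_x$, in the order displayed. Let
$$
\alpha:=\begin{pmatrix}2&3\\1&2\end{pmatrix},\qquad\phi_x:=\begin{pmatrix}1&8n_x\\0&1\end{pmatrix},\qquad J^+:=[1,3],\qquad J^-:=[-3,-1].
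$$
We have $\alpha(s)=2-1/(s+2)$. So for $\epsilon=\pm1$, the matrix $\alpha^\epsilon$ maps $(J^{-\epsilon})^c$ onto $J^\epsilon$. The intervals $O_x:=\phi_x[-3,3]$ are pairwise disjoint.

We let the letter $x$ stand also for the matrix $\phi_x\alpha^2\phi_x^{-1}$, and a word in $\mathcal B^{\pm1}$ for the corresponding product. Set $\cyl{x^\epsilon}:=\phi_xJ^\epsilon$. The matrix $x^\epsilon$ maps $\cyl{x^{-\epsilon}}^c$ into $\cyl{x^\epsilon}^\circ$, with derivative at most $1/9$. For a reduced word $v=v'x^\epsilon$, we set $\cyl v:=v'\cyl{x^\epsilon}$. The usual ping-pong argument gives the following properties of non-empty reduced words.
\begin{itemize}
\item[--] If $v'$ is a proper prefix of $v$, then $\cyl v\subseteq\cyl{v'}^\circ$.
\item[--] Different words of the same length have disjoint intervals.
\item[--] If $v$ has length $n$, the interval $\cyl v$ has length at most $2\cdot9^{1-n}$.
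\item[--] We have $v(\infty)\in\cyl v$. If $v$ does not end with $x^{\pm1}$, then $vO_x\subseteq\cyl v$.
\end{itemize}

\subsection{The automaton}

Consider the tree with vertices $0,1,2,*,0',1'$ and labelled edges
$$
0\xrightarrow{\,t_0\,}*,\qquad1\xrightarrow{\,t_1\,}*,\qquad2\xrightarrow{\,t_2\,}*,\qquad0'\xrightarrow{\,\iota\,}0,\qquad1'\xrightarrow{\,\iota\,}1.
$$
An edge traversed backwards reads the inverse of its label. Let $T_q$ be the label of the geodesic from $0$ to the vertex $q$. A pair $(q,x)$, with $x\in\mathcal B$, is \textit{free} if no edge at $q$ has label $x$.

The intervals $T_qO_x$ attached to the free pairs are contained in $\RR$ and pairwise disjoint. Indeed, let $(q,x)$ and $(q',x')$ be free with $q\neq q'$. The geodesic from $q$ to $q'$ has a reduced label $v=T_q^{-1}T_{q'}$, which neither begins with $x^{\pm1}$ nor ends with $x'^{\pm1}$. So $vO_{x'}\subseteq\cyl v$ is disjoint from $O_x$.

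For every free pair $k=(q,x)$ \emph{except $(0,\hh)$}, we attach to the tree a \textit{loop} at $q$ with label $x$. In the resulting graph, a word labels at most one walk from a given vertex. Set
$$
\tau:=t_0t_2^{-1}\,t_1t_0^{-1}\,t_2t_1^{-1},\qquad\code(b):=b\,\delta^{-1}\tau\quad(b\in\Sigma),
$$
and extend $\code$ to words by concatenation. Read two letters at a time, the word $\tau$ gives the walks $0\to2\to2\to1$ and $1\to1\to0\to0$. So it exchanges the vertices $0$ and $1$.

We attach to each loop $k$ a word $p_k$ and a letter $y_k$:
$$
(p_k,y_k):=\begin{cases}(\code(\theta(b)),\ \iota)&\text{if }k=(0,b)\text{ with }b\in\Sigma\setminus\{\hh\},\\(\text{empty word},\ \iota)&\text{if }k=(0,\delta),\\(\text{empty word},\ o_2)&\text{otherwise}.\end{cases}
$$
We also choose distinct words $z_k$ of the same length in the two letters $o_0$ and $o_1$. We assign them so that the intervals $\cyl{z_k}$ occur on the real line in the order opposite to that of the intervals $T_qO_x$, where $k=(q,x)$. The \textit{output} of the loop $k$, traversed in the direction $\epsilon=\pm1$, is
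$$
\out(k,\epsilon):=z_k\,p_k\,y_k^{-\epsilon}\,p_k^{-1}z_k^{-1}.
$$

\subsection{The simple roots}

Let $I$ be the set of pairs $i=(k,\epsilon)$, where $k=(q,x)$ is a loop and $\epsilon=\pm1$. We write $\bar\imath:=(k,-\epsilon)$, and we set
$$
h_k:=T_q\phi_x,\qquad g_k:=z_kp_k\phi_{y_k},
$$
$$
E_i:=\pm\,g_k\alpha^{-\epsilon}h_k^{-1},\qquad P_i:=g_kJ^{-\epsilon},\qquad P_i'
:=h_kJ^\epsilon.
$$
Then $E_i$ maps $(P_i')^c$ onto $P_i$. We have $h_k[-3,3]=T_qO_x$ and $g_k[-3,3]\subseteq\cyl{z_k}$. In particular, $g_k$ and $h_k$ are increasing on $[-3,3]$. It follows that the intervals $P_i$ are pairwise disjoint, that the intervals $P_i'$ are pairwise disjoint, and that these two families occur on the real line in opposite orders. Moreover, no $P_i'$ meets $\cyl\hh$.

Since $E_i(\infty)\in P_i$, the lower left entry of $E_i$ is non-zero. We choose the sign of $E_i$ so that this entry is positive. By construction,
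\begin{equation}\label{eq:readwrite}
E_i^{-1}E_{\bar\imath}=\pm\,T_q\,x^\epsilon\,T_q^{-1},\qquad E_iE_{\bar\imath}^{-1}=\pm\out(i).
\end{equation}

\begin{lemma}\label{lem:gram}
The form $(e_i,e_j):=\frac12\tr(E_iE_j^{-1})$ on $\RR^I$ is symmetric and satisfies \eqref{eq:form}.
\end{lemma}

\begin{proof}
Symmetry and the equality $(e_i,e_i)=1$ are clear. Modulo $2$, the matrices $\alpha$ and $\phi_x$ generate a group of order two whose elements have trace zero. So the form is integral.

Let $i\neq j$. Then $E_j^{-1}P_i\subseteq P_j'$, so $E_iE_j^{-1}$ maps $P_i$ into $P_i^\circ$. Let $s\in P_i$. By \eqref{eq:mobius}, the number $\mu(E_j^{-1},s)$ is positive exactly when $P_j$ lies to the right of $P_i$. Likewise, $\mu(E_i,E_j^{-1}s)$ is positive exactly when $P_j'$ lies to the right of $P_i'$. The orders are opposite, so the product of these numbers is negative. Lemma \ref{lem:trace} gives $\tr(E_iE_j^{-1})<-2$.
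\end{proof}

From now on we use the notation of Section \ref{sec:cone} for this form. Let $\Phi$ be the linear map from $\RR^I$ to $2\times2$ matrices with $\Phi(e_i)=E_i$. Denoting by $Y^{\rm adj}$ the adjugate of a matrix $Y$, we have $2(c,c')=\tr(\Phi(c)\Phi(c')^{\rm adj})$. The identity $YE_i^{\rm adj}+E_iY^{\rm adj}=\tr(YE_i^{\rm adj})$ gives
$$
\Phi(s_i(c))=-E_i\,\Phi(c)^{\rm adj}E_i.
$$
So the matrices $E(\ii):=\Phi(\beta(\ii))$ lie in $\SL_2(\ZZ)$ and satisfy $E(j\ii)=-E_jE(\ii)^{-1}E_j$.

We define arcs $P(\ii)$ and $P'(\ii)$ for all paths by $P(j):=P_j$, $P'(j):=P_j'$ and
\begin{equation}\label{eq:arcs}
P(j\ii):=E_jP'(\ii),\qquad P'(j\ii):=E_j^{-1}P(\ii).
\end{equation}
Induction on the length gives the following properties.
\begin{itemize}
\item[--] We have $P(\ii j)\subseteq P(\ii)^\circ$ and $P'(\ii j)\subseteq P'(\ii)^\circ$.
\item[--] Different paths $\ii$ of the same length have disjoint arcs $P(\ii)$, and disjoint arcs $P'(\ii)$.
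\item[--] The matrix $E(\ii)$ maps $P'(\ii)^c$ onto $P(\ii)$.
\end{itemize}

Let $v$ be a reduced word labelling a walk from $0$ whose last step is a loop. Let $i_1,\dots,i_m\in I$ be the oriented loops of this walk, with $i_m=(k,\epsilon)$. Since $v$ is reduced and the other edges form a tree, $i_{t+1}\neq\bar\imath_t$. Hence
$$
\ii(v):=i_1\bar\imath_1\,i_2\bar\imath_2\cdots i_{m-1}\bar\imath_{m-1}\,i_m
$$
is a path. By \eqref{eq:readwrite} and \eqref{eq:arcs}, we have
\begin{equation}\label{eq:walk}
P'(\ii(v))=\cyl v,\qquad P(\ii(v))=\out(i_1)\cdots\out(i_{m-1})\,z_kp_k\cyl{y_k^{-\epsilon}}.
\end{equation}

\subsection{The computation}

Fix an admissible word $w$, with its letters $\omega_0,\omega_1,\dots$ as in Section \ref{sec:prelim}, and let $U:=\code(w)$. The \textit{skeleton} of a word is obtained by deleting its blank letters. If the skeleton is reduced, then only blank letters cancel when the word is reduced. We write $\Theta_j:=\code(\theta(\omega_{2j}))$.

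\begin{lemma}\label{lem:run}
There are reduced words $u_n$, defined whenever $\omega_0,\omega_2,\dots,\omega_{2n-2}$ differ from $\hh$, with $u_0=U$ and with the following properties.
\begin{enumerate}
\item The word $u_n$ ends with a non-blank letter, and its skeleton is
$$
U\prod_{j=0}^{n-1}\bigl(\Theta_j\,\iota^{-1}\Theta_j^{-1}\iota\bigr).
$$
\item The word $u_n$ has a prefix $v\,\omega_{2n}$, where $v$ labels a closed walk at $0$.
\item If $\omega_{2n}\neq\hh$, then $u_n$ is a prefix of $u_{n+1}$. Moreover, there are a prefix $v_n$ of $u_n$ and a path $\ii_n$, both of length greater than $n$, such that
$$
P'(\ii_n)=\cyl{v_n},\qquad UP(\ii_n)=\cyl{u_{n+1}}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that $u_n$ satisfies 1. The factors $U,\Theta_0,\dots,\Theta_{n-1}$ spell the code of the word $w\,\theta(\omega_0)\cdots\theta(\omega_{2n-2})$, which begins with $\omega_0\omega_1\cdots\omega_{2n}$. Let $v$ be the part of $u_n$ before this occurrence of $\omega_{2n}$. We read $v$ from the vertex $0$.

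Blank letters are loops at every vertex. Each word $\code(\omega_l)$ with $l<2n$ can be read and exchanges $0$ and $1$, because $\hh$ does not occur for even $l$. A factor $\iota^{-1}\Theta_j^{-1}\iota$ leads from $0$ or $1$ to $0'$ or $1'$, follows loops there, and comes back. So $\omega_l$ is read at the vertex $l\bmod2$, and $v$ labels a closed walk at $0$. This proves 2.

Assume that $\omega_{2n}\neq\hh$. Let $v_n$ be the prefix of $u_n$ ending with the letter $\delta^{-1}$ of $\code(\omega_{2n})$. It labels a walk from $0$, with oriented loops $i_1,\dots,i_m$. Those whose output is not entirely blank are the loops $(0,\omega_{2j})$, traversed forwards, each followed by $(0,\delta)$, traversed backwards, for $0\leq j\leq n$. Their outputs have skeletons $\Theta_j\iota^{-1}\Theta_j^{-1}$ and $\iota$. Let $u_{n+1}$ be the reduction of
\begin{equation}\label{eq:next}
U\out(i_1)\cdots\out(i_{m-1})\,z_{(0,\delta)}\,\iota.
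\end{equation}
The skeleton of \eqref{eq:next} is the word required in 1. It is reduced, because the words $\Theta_j$ are non-empty. So only blank letters cancel, and $u_{n+1}$ satisfies 1. With $\ii_n:=\ii(v_n)$, the two equalities in 3 follow from \eqref{eq:walk}.

It remains to see that $u_n$ is a prefix of $u_{n+1}$. For $n=0$ this is clear. For $n>0$, the word $v_{n-1}$ is a prefix of $v_n$ by induction. So the unreduced word defining $u_n$ is a prefix of \eqref{eq:next}, and its last letter does not cancel.
\end{proof}

We now define the linear form
$$
\ell:\ZZ^I\longrightarrow\ZZ,\qquad\ell(c):=\tr\bigl(U\Phi(c)\bigr).
$$

\begin{lemma}\label{lem:signs}
The form $\ell$ takes both signs on $K$.
\end{lemma}

\begin{proof}
The word $U$ begins with $\omega_0$ and ends with $t_1^{-1}$, while every $P_i$ lies in $O_{o_0}\cup O_{o_1}$. Therefore
\begin{equation}\label{eq:start}
UP_i\subseteq\cyl U\subseteq O_{\omega_0}^\circ\qquad(i\in I).
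\end{equation}
The point $U^{-1}(\infty)$ lies in $O_{t_1}$, to the right of every $P_i$. So $\mu(U,-)$ has constant sign on the union of the $P_i$.

Let $i$ be an orientation of the loop $(0,o_0)$ or of the loop $(0,\delta)$. Then $P_i'$ lies to the left of $O_{\omega_0}$ in the first case, and to its right in the second. In both cases $UE_i$ maps $O_{\omega_0}$ into its interior. The sign of $\mu(E_i,-)$ on $O_{\omega_0}$ is positive in the first case and negative in the second. By Lemma \ref{lem:trace}, the form $\ell$ has opposite signs on the two corresponding vectors $e_i+e_{\bar\imath}$ of $K$.
\end{proof}

\begin{prop}\label{prop:halt}
If $w$ halts, then $\ell$ satisfies the hypothesis of Proposition \ref{prop:test}.1.
\end{prop}

\begin{proof}
Let $n$ be the integer with $\omega_{2n}=\hh$. The proof has two steps.

\bigskip

\underline{Step 1.} We show that $UP(\ii)\cap P'(\ii)=\emptyset$ for all paths $\ii$ longer than a bound depending only on $w$.

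Let $\ii$ be longer than $\ii_0,\dots,\ii_{n-1}$, and more than twice as long as $u_n$. Suppose that $\eta\in UP(\ii)\cap P'(\ii)$. By \eqref{eq:start}, we have $\eta\in\cyl{u_0}$. Assume that $\eta\in\cyl{u_j}$ for some $j<n$. Then $\eta\in\cyl{v_j}=P'(\ii_j)$, so $\ii_j$ is a prefix of $\ii$. Hence $\eta\in UP(\ii_j)=\cyl{u_{j+1}}$. By induction and Lemma \ref{lem:run}.2,
$$
\eta\in\cyl{u_n}\subseteq v\cyl\hh,
$$
where $v$ labels a closed walk at $0$.

By \eqref{eq:readwrite}, the matrix $v^{-1}$ is, up to sign, a product of factors $E_j^{-1}E_{j'}$, one for each loop of this walk. By \eqref{eq:arcs}, the matrix $E_{j'}$ turns an arc $P'(\jj)$ into an arc $P(\jj')$, where $\jj'$ is obtained from $\jj$ by adding or deleting a first letter. This holds as long as $\jj$ has length at least two. In the same way, $E_j^{-1}$ turns arcs $P(-)$ into arcs $P'(-)$. So $v^{-1}P'(\ii)=P'(\jj)$ for some path $\jj$. Thus $v^{-1}\eta$ lies both in $\cyl\hh$ and in some $P_j'$, which is impossible.

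\bigskip

\underline{Step 2.} Let $\ii$ be as in Step 1, with last letter $i$, and let $j\neq i$. Set $J:=P'(\ii)^c$.

The matrix $UE(\ii)$ maps $J$ onto $UP(\ii)$, which lies in $J^\circ$ by Step 1. The matrix $M:=E(\ii)^{-1}E(\ii j)$ also maps $J$ into $J^\circ$, because
$$
E(\ii j)J\subseteq P(\ii j)\subseteq P(\ii)^\circ=E(\ii)J^\circ.
$$
Its trace is $2(\beta(\ii),\beta(\ii j))=2(e_i,s_i(e_j))=2m_{ij}>0$. By Lemma \ref{lem:trace}, the numbers $\ell(\beta(\ii))=\tr(UE(\ii))$ and $\ell(\beta(\ii j))=\tr(UE(\ii)M)$ are non-zero and have the same sign.
\end{proof}

\begin{prop}\label{prop:loop}
If $w$ does not halt, then $\ell$ satisfies the hypothesis of Proposition \ref{prop:test}.2.
\end{prop}

\begin{proof}
The paths $\ii_n$ of Lemma \ref{lem:run} are defined for all $n$. The matrix $M_n:=UE(\ii_n)$ maps $\cyl{v_n}^c$ onto $\cyl{u_{n+1}}$, which is contained in $\cyl{v_n}$. So both $M_n(\infty)$ and $M_n^{-1}(\infty)$ lie in $\cyl{v_n}$, an interval of length at most $2\cdot9^{-n}$. Since $\beta(\ii_n)\geq0$, the entries of $M_n=U\Phi(\beta(\ii_n))$ are bounded by $\gamma|\beta(\ii_n)|$ for some constant $\gamma$. Formula \eqref{eq:mobius} gives
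$$
|\ell(\beta(\ii_n))|=|\tr M_n|\leq2\gamma\,9^{-n}\,|\beta(\ii_n)|,
$$
as required.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
Let $Z$ be the variety attached by Definition \ref{def:Z} to the form of Lemma \ref{lem:gram}, and let $r:=|I|-1$. Both are determined by the fixed tag system and the choices made above.

Given a Turing machine, compute the word $w$ of Theorem \ref{thm:tag}, the matrix $U$, the form $\ell$, and a basis $c^1,\dots,c^r$ of $\Lambda=\ker\ell$. Set $L_s:=L(c^s)$, so that $\Rc_{(L_1,\dots,L_r)}(Z)=R_\Lambda$. By Lemma \ref{lem:signs}, Proposition \ref{prop:test} applies, and the $L_s$ generate a subgroup containing an ample class. By Propositions \ref{prop:halt} and \ref{prop:loop}, the ring $R_\Lambda$ is finitely generated if and only if $w$ halts.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
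Apply Theorem \ref{thm:universal} to the variety and the line bundles given by Theorem \ref{thm:fixed}.
\end{proof}

\end{document}
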